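# Approximating Resource Minimization for Fire Containment on Directed Graphs with Arbitrary Budgets

Claude

*Autonomous unpublished manuscript*

**Abstract**

In Resource Minimization for Fire Containment (RMFC), a fire spreads through a graph in discrete steps, and one seeks the smallest number of vertices to fireproof per step so that a given set never burns. Blauth, Nöbel, and Zenklusen recently settled its approximability on trees, through a smooth variant whose budget may change from step to step. On general graphs, the best published approximation factor is $O(\sqrt n)$, and it requires uniform budgets.

We give a polynomial-time $2^{O(\sqrt{\log n})}$-approximation and a quasi-polynomial-time polylogarithmic approximation for the smooth variant on all *directed* graphs and for *all* budget sequences. With the same increase of the budgets, we can also keep the burned weight within a factor $1+\varepsilon$ of the optimum. Both algorithms round a Sherali–Adams relaxation of the arrival times of the fire. We also show that the Unique Games Conjecture, for which a proof was recently released, rules out every constant factor, even for undirected graphs and uniform budgets.

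# 1 Introduction

The firefighter model of Hartnell [7] describes a race between a spreading process and an attempt to contain it. A fire breaks out at the *root* $r$ of a directed graph $G=(V,E)$ with $n$ vertices. In step $t=1,\dots,n$, we first fireproof a set $R_t$ of non-burning vertices. Then every out-neighbor of a burning vertex catches fire, unless it has been fireproofed. Undirected graphs are the special case in which arcs come in opposite pairs. *Resource Minimization for Fire Containment* (RMFC) asks for the smallest budget $B$ such that some strategy with $|R_t|\le B$ for all $t$ keeps the fire away from a given set $\Gamma\subseteq V\setminus\{r\}$.

On trees, this problem is now well understood. No factor below 2 is possible unless P = NP [9]. After an $O(\log^* n)$-approximation [5] and a constant-factor approximation [1], Blauth, Nöbel, and Zenklusen [4] obtained the optimal factor 2. They derive it from a PTAS for *smooth* RMFC (SRMFC). Here one is given budgets $B_1,\dots,B_n\ge0$, and the goal is to protect $\Gamma$ with minimum *stretch*, which is the least $\alpha$ satisfying
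$$|R_1|+\dots+|R_t|\le\alpha\,(B_1+\dots+B_t)\qquad\forall t\in[n].$$

Much less is known about general graphs. Anshelevich, Chakrabarty, Hate, and Swamy [2] gave an $O(\sqrt n)$-approximation for RMFC, and we are not aware of a published improvement. Logarithmic factors are known for directed layered graphs [2, 5].

In trees and in directed layered graphs, a vertex can catch fire at only one time, which is known in advance. In general graphs, fireproofing can force the fire onto a detour, and the time gained pays for further fireproofing. With non-uniform budgets, these delays must be achieved exactly, because a large budget may become available at one particular step. This leaves two basic questions:

- Can fire containment be approximated within a subpolynomial factor on all directed graphs, and for all budget sequences?
- Is a constant factor possible, as it is on trees?

## 1.1 Our results

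We answer the first question positively. Our algorithms are randomized. Their guarantees always hold, and their running times hold in expectation.

**Theorem 1.1.** *There is a polynomial-time $2^{O(\sqrt{\log n})}$-approximation for SRMFC, and for RMFC, on directed graphs.*

**Theorem 1.2.** *There is a $(\log n)^{O(1)}$-approximation for SRMFC, and for RMFC, on directed graphs that runs in time $n^{O(\log n)}$.*

The same approach applies when the goal is to limit the damage rather than to protect a given set.

**Theorem 1.3.** *Fix $\varepsilon>0$. Given a rooted directed graph with budgets and nonnegative vertex weights, let $\mathrm{OPT}$ be the least weight burned by a strategy of stretch at most 1. One can compute a strategy that burns weight at most $(1+\varepsilon)\mathrm{OPT}$, with stretch $2^{O(\sqrt{\log n})}$ in polynomial time, and with stretch $(\log n)^{O(1)}$ in time $n^{O(\log n)}$.*

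For the second question, Lee [10] gave a negative answer under a strengthening of Khot's Unique Games Conjecture (UGC) [8] that includes an expansion condition. We show that the standard conjecture suffices.

**Theorem 1.4.** *Assuming the UGC, RMFC on undirected graphs has no polynomial-time constant-factor approximation unless $\mathrm P=\mathrm{NP}$.*

The recent preprint [13] gives a proof of the UGC, which removes this assumption. Whether a polylogarithmic factor can be reached in polynomial time on directed graphs is not settled here.

## 1.2 Further related work

Delaying a fire is a *length-bounded cut* problem, in which one destroys all short paths between two vertex sets. Baier et al. [3] gave approximations with polynomial factors for it and showed that its natural LP has a polynomial integrality gap. Lee [10] proved the bicriteria hardness result from which we deduce Theorem 1.4.

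We use several known tools:

- the hierarchy of Sherali and Adams [15];
- McShane's representation of a Lipschitz function as a minimum of cones [11];
- the exponential random shifts of Miller, Peng, and Xu [12];
- the formula of Rockafellar and Uryasev for conditional value-at-risk [14];
- reweighting by potentials, as in scaling algorithms for shortest paths [6].

Grouping the steps by their cumulative budget follows the compression of [1, 4]. Our main technical contribution is the recursive rounding of Sections 4 and 5.

## 1.3 Organization of the paper

Section 2 outlines the approach and states three intermediate theorems. Section 3 introduces basic rounding operations, which Sections 4 and 5 assemble into our two rounding procedures. Section 6 turns these into firefighting strategies. Section 7 proves Theorem 1.4, and Section 8 derives Theorems 1.1–1.3.

# 2 High-level outline of our approach

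We write $z_+=\max\{z,0\}$ and $z_-=(-z)_+$, and logarithms are binary unless indicated otherwise. Throughout, $N$ is an upper bound on the size of the instance, which we may take to exceed any fixed constant. We work in one of two regimes, each specifying a degree $d$, a loss $\Lambda$, and the meaning of "efficiently":

| regime | $d$ | $\Lambda$ | expected time |
|---|---|---|---|
| (a) | $3$ | $2^{O(\sqrt{\log N})}$ | polynomial |
| (b) | $6\lceil\log N\rceil+2$ | $(\log N)^{O(1)}$ | $N^{O(\log N)}$ |

## 2.1 A unified statement

All our algorithmic results follow from the next theorem, in which $N=O_\varepsilon(n^2)$. We write $R_{\le t}=R_1\cup\dots\cup R_t$.

**Theorem 2.1.** *Fix $\varepsilon>0$. Given $G$, $r$, $\Gamma$, weights $\omega\in\mathbb Q_{\ge0}^V$, and integers $0\le b_1\le\dots\le b_n\le n$, call a strategy* feasible *if it protects $\Gamma$ and satisfies $|R_{\le t}|\le b_t$ for all $t$. In both regimes, one can efficiently either certify that no strategy is feasible, or compute a strategy that*

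- *protects $\Gamma$,*
- *satisfies $|R_{\le t}|\le O(\Lambda^2\log^3N)\cdot b_t$ for all $t$, and*
- *burns at most $1+\varepsilon$ times the weight burned by any feasible strategy.*

## 2.2 Local distributions and exact delays

A *local distribution* $X$ of degree $d$ on a set $U$ specifies, for each $S\subseteq U$ with $|S|\le d$, a finitely supported distribution of real labels $(X_v)_{v\in S}$. These distributions must agree on common subsets. Probabilities and expectations involving at most $d$ labels are therefore well defined. For labels in $\{0,\dots,L\}$, the local distributions form a polytope described by $(|U|(L+1))^{O(d)}$ variables and constraints [15].

Let $(U,A)$ be a directed graph with lengths $\ell\in\mathbb Z_{\ge0}^A$. The *violation probability* of an arc $e=(u,v)$ is
$$x_e(X):=\Pr[X_v-X_u>\ell_e].$$
In our application, labels are arrival times of the fire, and violated arcs correspond to fireproofed vertices. We repeatedly use the following consequence of $\ell\ge0$:

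$(\ast)$ *Applying the same nondecreasing 1-Lipschitz map to the labels of both endpoints of an arc creates no new violation.*

We divide time into $O(\log n)$ phases, in each of which $b_t$ varies by at most a factor 2. In each phase, the next theorem holds the fire back for the entire length of the phase.

**Theorem 2.2.** *Let $X$ be a local distribution of degree $d$ on $U$ with labels in $\{0,\dots,L\}$, where $|U|,|A|,L\le N$. Let $k$ be an integer with $\sum_e x_e(X)\le k$. Suppose that $S,S'\subseteq U$, $p\ge0$, and $\zeta\ge4/\log^2N$ satisfy*
$$\Pr[X_v>0]\le p\quad\forall v\in S,\qquad\Pr[X_v=L]\ge p+\zeta\quad\forall v\in S'.$$
*In both regimes, one can efficiently compute $F\subseteq\{e:x_e(X)>0\}$ with $|F|\le O(\Lambda^2\log^3N)\cdot k$ such that every $S$–$S'$ path in $(U,A\setminus F)$ has length at least $L$.*

## 2.3 Rounding expected labels

It suffices to close a small fraction of the gap between the current distance and $L$, because we can then reweight the arcs and repeat. The following theorem provides this step.

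**Theorem 2.3.** *Let $Z$ be a local distribution of degree $d$ on $U$ with labels in $\{0,\dots,g\}$, where $g\ge1$ and $|U|,|A|,g\le N$. In both regimes, one can efficiently sample $Y\colon U\to\mathbb R$ such that*

- *$|Y(v)-\mathbb EZ_v|\le g/\log^2N$ for all $v\in U$, always, and*
- *$\Pr[Y(v)-Y(u)>\Lambda\ell_e]\le\Lambda\,(x_e(Z)+N^{-2})$ for all $e=(u,v)\in A$.*

The function $v\mapsto\mathbb EZ_v$ may violate every arc by a small amount. We must concentrate these violations on few arcs.

To this end, we write the function as a minimum of functions attached to centers $c\in U$. Near its center, each of them is a mixture of two parts. The first describes labels close to $Z_c$ and has a much smaller range. The second describes labels far from $Z_c$ and has small probability. We round both parts recursively, until either the range or the probability is negligible.

In regime (a), both parts are controlled by quantities that involve only two labels. This keeps the LP small and loses a constant factor per level. In regime (b), we separate the parts by conditioning. This needs a higher degree, but it loses only a factor $1+O(1/\log N)$ per level.

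# 3 Basic rounding operations

Fix a directed graph with nonnegative integer lengths and at most $N$ vertices. For a function $Y$ on vertices, an arc $e=(u,v)$, a *slope* $\beta\ge1$, and $\tau>0$, define the *excess* and the *charge* by
$$\mathrm{ex}_\beta(Y,e):=(Y(v)-Y(u)-\beta\ell_e)_+,\qquad \mathrm{ch}_{\beta,\tau}(Y,e):=\mathrm{ex}_\beta(Y,e)+\tau\cdot\mathbf 1[\mathrm{ex}_\beta(Y,e)>0].$$
For $\lambda\ge1$ and any constant $z$, we have
$$\mathrm{ch}_{\beta,\tau}(Y,e)\le\lambda\,\mathrm{ch}_{\beta,\tau/\lambda}(Y,e),\qquad\mathrm{ch}_{\lambda\beta,\tau}(\lambda Y+z,e)\le\lambda\,\mathrm{ch}_{\beta,\tau}(Y,e).\tag1$$
Moreover, for $\beta\ge2$ and $z\ge0$,
$$Y(v)-Y(u)\le2\ell_e+z-\tau\quad\Longrightarrow\quad\mathrm{ch}_{\beta,\tau}(Y,e)\le z.\tag2$$

Both procedures use a parameter $\gamma\in(0,1]$ and integers
$$K:=1+\lceil\log_{1+\gamma}(N^2/\gamma)\rceil,\qquad H\ge24(K+1)^2.$$
Since $K\ge\max\{1/\gamma,\log N\}$, we have $H\ge24/\gamma$ and $H\ge\log N$. At *scale* $i\in\mathbb Z_{\ge0}$, we use the range $\rho_i$, the precision $\eta_i$, and two finer lengths:
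$$\rho_i:=H^{i+3},\qquad\eta_i:=H^i,\qquad w_i:=H^{i-1},\qquad\tau_i:=\gamma w_i.$$

At scale 0, ordinary threshold rounding suffices.

**Lemma 3.1.** *Given a function $\varphi$, one can sample $Y$ with $|Y-\varphi|\le1$ such that $\mathbb E\,\mathrm{ch}_{\beta,\tau}(Y,e)\le2\,\mathrm{ex}_1(\varphi,e)$ for all arcs $e$, all $\beta\ge1$, and all $\tau\le1$.*

*Proof.* Let $Y=\lfloor\varphi+\theta\rfloor$ with $\theta$ uniform in $[0,1)$. Since $\ell_e$ is an integer, $\mathrm{ex}_1(Y,e)$ is an integer with expectation $\mathrm{ex}_1(\varphi,e)$. The charge is at most twice this integer. □

The next operation approximates a convex combination of two functions. It is useful because the weight $p$ scales down the whole charge of the second function, including the indicator term.

**Lemma 3.2 (mixing).** *Given functions $Y',Y''$ on a common domain, $p\in(0,1)$, and $w>0$, one can sample $Y$ with $|Y-(1-p)Y'-pY''|\le w$ such that, for $\tau=\gamma w$, every $\beta\ge1$, and every arc $e$ in the domain,*
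$$\mathbb E\,\mathrm{ch}_{\beta,\tau}(Y,e)\le\mathrm{ch}_{\beta,\tau}(Y',e)+(1+\gamma)\,p\,\mathrm{ch}_{\beta,\tau}(Y'',e).$$

*Proof.* Place intervals of length $w$ on the real line with period $w/p$ and a uniformly random offset. Let $\sigma(y)$ be the integral from $0$ to $y$ of the indicator function of their union. Then $\sigma$ is nondecreasing and 1-Lipschitz, and $|\sigma(y)-py|\le w$. Set
$$\Psi(y',y''):=y'+\sigma(y''-y'),\qquad Y:=\Psi(Y',Y'').$$
This gives the claimed error. The map $\Psi$ is nondecreasing and 1-Lipschitz in each argument, and $\Psi(y'+z,y''+z)=\Psi(y',y'')+z$.

Let $\xi'$ and $\xi''$ be the excesses of $Y'$ and $Y''$ on $e=(u,v)$, and let $y=Y''(u)-Y'(u)$. Then
$$Y(v)\le\beta\ell_e+\Psi(Y'(u)+\xi',\,Y''(u)+\xi'')\le\beta\ell_e+Y(u)+\xi'+\xi,$$
where $\xi:=\sigma(y+\xi'')-\sigma(y)$. Hence
$$\mathrm{ch}_{\beta,\tau}(Y,e)\le\mathrm{ch}_{\beta,\tau}(Y',e)+\xi+\tau\mathbf 1[\xi>0].$$
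If $\xi''=0$, then $\xi=0$. Otherwise, $\mathbb E\xi=p\xi''$ and $\Pr[\xi>0]\le p(1+\xi''/w)$. The last two terms therefore have expectation at most $p(\xi''+\tau+\gamma\xi'')\le(1+\gamma)p(\xi''+\tau)$. □

All our data are rational. The random offsets in these two lemmas can thus be drawn from a grid containing all numbers involved, with the same estimates.

The last operation combines approximations of several functions into an approximation of their minimum. Random shifts, as in [12], ensure that few functions matter at any one vertex.

**Lemma 3.3 (gluing).** *Let $\delta>0$. Consider at most $N^2$ functions $f_c\colon U_c\to\mathbb R$ whose domains cover $U$, and let $\varphi(v)=\min_cf_c(v)$, where minima at $v$ range over the $c$ with $v\in U_c$. One can sample shifts $s_c$ and index sets $\mathcal N(v)\subseteq\{c:v\in U_c\}$ with the following properties.*

1. *$\mathbb E|\mathcal N(v)|\le(1+\gamma)^3$.*
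2. *Every $c\in\mathcal N(v)$ satisfies $f_c(v)\le\varphi(v)+(2K+2)\delta$.*
3. *Let $Y_c$ be any functions with $|Y_c-f_c|\le\delta$, and set $Y:=\min_c(Y_c-s_c)$. Then $-(2K+1)\delta\le Y-\varphi\le\delta$, and every index attaining the minimum at $v$ lies in $\mathcal N(v)$.*

*Proof.* Let $s_c=2\delta k_c$, where the $k_c\in\{0,\dots,K\}$ are independent and $\Pr[k_c\ge k]=(1+\gamma)^{-k}$ for $0\le k\le K$. Let $\mathcal N(v)$ consist of the $c$ for which $f_c(v)-s_c$ is within $2\delta$ of $\min_{c'}(f_{c'}(v)-s_{c'})$. Properties 2 and 3 follow from this definition and from $0\le s_c\le2K\delta$.

For property 1, fix $v$, $c$, and all shifts other than $s_c$. If $c$ can lie in $\mathcal N(v)$ at all, there is a $k\in\{0,\dots,K\}$ such that this happens exactly when $k_c\ge k$.

- If $k\ge K-1$, its probability is at most $(1+\gamma)^{1-K}\le\gamma/N^2$.
- Otherwise, $k_c\ge k+2$ makes $c$ the unique minimizer of $f_{c'}(v)-s_{c'}$. So $\Pr[c\in\mathcal N(v)]$ is at most $(1+\gamma)^2$ times the probability that $c$ is the unique minimizer.

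Averaging over the other shifts and summing over $c$ gives $\mathbb E|\mathcal N(v)|\le(1+\gamma)^2+\gamma\le(1+\gamma)^3$. □

If $c$ attains the minimum defining $Y$ at the tail of $e=(u,v)$, and $v\in U_c$, then
$$Y(v)-Y(u)\le Y_c(v)-Y_c(u).\tag3$$
By changing signs, the lemma also applies to maxima. In that case, (3) holds for an index attaining the maximum at the head $v$, provided that $u\in U_c$.

# 4 Rounding in polynomial time (Theorem 2.3, regime (a))

In this section $\gamma=1$, so $\tau_i=w_i$. Fix a local distribution $Z$ of degree 3, and write $x_e=x_e(Z)$ and $\Delta_{uv}=(Z_v-Z_u)_+$.

## 4.1 A two-parameter family of distances

For a nonnegative random variable $W$ and $P\in(0,1]$, let
$$\|W\|_P:=\min_{z\ge0}\Big(z+\frac1P\,\mathbb E(W-z)_+\Big).$$
This is the mean of the top $P$-fraction of $W$ [14]. It is monotone in $W$. It is also subadditive, because $(W+W'-z-z')_+\le(W-z)_++(W'-z')_+$. We need three further properties:
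$$\|W\|_P\le\mathbb EW/P,\tag4$$
$$\mathbb E[W\mathbf 1_{\mathcal E}]\le P\,\|W\|_P\quad\text{for every event $\mathcal E$ with }\Pr[\mathcal E]\le P,\tag5$$
$$\|W\|_P\ge T\min\{1,\Pr[W\ge T]/P\}\quad\text{for every }T>0.\tag6$$
For (4), take $z=0$. For (5), use $W\mathbf 1_{\mathcal E}\le z\mathbf 1_{\mathcal E}+(W-z)_+$. For (6), use $\mathbb E(W-z)_+\ge(T-z)_+\Pr[W\ge T]$.

Fix an integer $J\geq 1$. For $i\ge0$ and $0\le j\le J$, define
$$P_j:=H^{j-J},\qquad D_{i,j}(u,v):=\big\|\min\{\Delta_{uv},\rho_i\}\big\|_{P_j}.$$
Under the joint distribution of any three labels, $\Delta_{cv}\le\Delta_{cu}+\Delta_{uv}$. Hence $D_{i,j}$ satisfies the directed triangle inequality. Also $D_{i,j}\le\rho_i$, and choosing $z=\ell_e$ shows that every arc $e=(u,v)$ satisfies
$$D_{i,j}(u,v)\le\ell_e+\rho_ix_e/P_j.\tag7$$
We call $\varphi\colon U\to\mathbb R$ an *$(i,j)$-function* if $\varphi(v)-\varphi(u)\le D_{i,j}(u,v)$ for all $u,v\in U$.

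## 4.2 The recursion

Let $\beta_k:=3^k$, $C_k:=2\cdot73^k$, and $\bar x_e:=x_e+H^{-J}$.

**Lemma 4.1.** *Let $\varphi$ be an $(i,j)$-function on a vertex set $U$, and let $A$ be a set of arcs within $U$. One can sample $Y$ with $|Y-\varphi|\le\eta_i$ and*
$$\mathbb E\,\mathrm{ch}_{\beta_{i+j},\tau_i}(Y,e)\le C_{i+j}\,\rho_i\bar x_e/P_j\qquad\forall e\in A.$$
*The expected running time is $16^{i+j}$ times a polynomial in the input size.*

*Proof.* If $A=\emptyset$, return $\varphi$. Otherwise, we use induction on $k=i+j$. If $i=0$, apply Lemma 3.1 and (7). If $j=0$, return $\varphi$; every charge is then at most $\rho_i+\tau_i\le2\rho_i\bar x_e/P_0$.

Now let $i,j\ge1$. Drop the indices of $\rho_i,\eta_i,w_i,P_j$, and set $T:=\rho_{i-1}$.

*Splitting around a center.* For $c,v\in U$, define
$$a_c(v):=D_{i-1,j}(c,v),\qquad b_c(v):=\frac HP\,\mathbb E\min\{(\Delta_{cv}-T)_+,\rho\},$$
and let $U_c:=\{v\in U:a_c(v)\le T/H\}$. By the triangle inequality, $a_c$ is an $(i-1,j)$-function.

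We claim that $b_c$ is an $(i,j-1)$-function on $U_c$. For $v\in U_c$, inequality (6) gives $\Pr[\Delta_{cv}\ge T]\le P/H=P_{j-1}$. Moreover, pointwise,
$$\min\{(\Delta_{cv}-T)_+,\rho\}-\min\{(\Delta_{cu}-T)_+,\rho\}\le\min\{\Delta_{uv},\rho\}\cdot\mathbf 1[\Delta_{cv}\ge T].$$
Taking expectations and applying (5) yields $b_c(v)-b_c(u)\le D_{i,j-1}(u,v)$, as claimed.

On $U_c$, define
$$f_c:=\varphi(c)+3\Big(\big(1-\tfrac1H\big)a_c+\tfrac1Hb_c\Big).$$
Subadditivity and (4) give $\varphi(v)-\varphi(c)\le D_{i,j}(c,v)\le a_c(v)+b_c(v)/H$. As $H\ge3$, it follows that
$$f_c(v)\ge\varphi(v)+a_c(v).\tag8$$
Since also $c\in U_c$ and $f_c(c)=\varphi(c)$, we have $\varphi=\min_cf_c$.

*The procedure.* Sample shifts by Lemma 3.3 with $\delta=9w$, and note that $(2K+2)\delta\le\eta$. Let
$$A_c:=\{(u,v)\in A:\ c\in\mathcal N(u),\ v\in U_c\}.$$
Round $a_c$ and $b_c$ recursively on $(U_c,A_c)$. Mix the results by Lemma 3.2, with $p=1/H$, to obtain $M_c$. Return
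$$Y:=\min_c(Y_c-s_c),\qquad\text{where } Y_c:=\varphi(c)+3M_c.$$
We have $|Y_c-f_c|\le3(\eta_{i-1}+\eta/H+w)=\delta$. Lemma 3.3 therefore gives $|Y-\varphi|\le\eta$ and
$$Y(v)-Y(u)\le\varphi(v)-\varphi(u)+\eta\qquad\forall u,v\in U.\tag9$$

*Charges.* Condition on the shifts. For $e\in A_c$, the induction hypothesis, Lemma 3.2, and (1) give
$$\mathbb E\,\mathrm{ch}_{\beta_k,w}(Y_c,e)\le3\Big(H\cdot C_{k-1}\frac{(\rho/H)\,\bar x_e}{P}+\frac2H\cdot C_{k-1}\frac{\rho\,\bar x_e}{P/H}\Big)=9C_{k-1}\frac{\rho\bar x_e}P.$$

Let $e=(u,v)\in A$, and let $c\in\mathcal N(u)$ attain the minimum at $u$. If $v\in U_c$, then $e\in A_c$, and by (3) the charge of $Y$ is at most that of $Y_c$.

If $v\notin U_c$, then $a_c(v)>T/H=H\eta$, whereas $a_c(u)\le\eta$ by (8) and property 2 of Lemma 3.3. Thus
$$D_{i,j}(u,v)\ge D_{i-1,j}(u,v)\ge a_c(v)-a_c(u)\ge\eta+w.$$
By (9) and (7), we get
$$Y(v)-Y(u)\le2D_{i,j}(u,v)-w\le2\ell_e+2\rho x_e/P-w.$$
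So the charge is at most $2\rho x_e/P$, by (2).

In both cases,
$$\mathrm{ch}_{\beta_k,w}(Y,e)\le\frac{2\rho x_e}P+\sum_{c:\,e\in A_c}\mathrm{ch}_{\beta_k,w}(Y_c,e).$$
The sum has at most $|\mathcal N(u)|$ terms, and $\mathbb E|\mathcal N(u)|\le8$. Since $2+72C_{k-1}\le C_k$, the claimed bound follows.

*Running time.* We have $\mathbb E\sum_c|A_c|\le8|A|$, and each $A_c$ is used in two calls. So the expected number of calls at depth $m$ with a nonempty arc set is at most $16^m|A|$. Each of them does polynomial work and makes at most $2|U|$ further calls. Calls with an empty arc set return at once. □

*Proof of Theorem 2.3 in regime (a).* Let $H=2^{\lceil\sqrt{\log N}\rceil}$, which is at least $24(K+1)^2$ for large $N$. Let $J=\lceil2\log_HN\rceil$ and $i=\lceil\log_Hg\rceil$, so that $i+J=O(\sqrt{\log N})$.

Multiply all labels and lengths by $H^3$. This preserves $x_e$, and the labels now lie in $[0,\rho_i]$. As $P_J=1$, inequality (5) shows that $v\mapsto\mathbb EZ_v$ is an $(i,J)$-function. Apply Lemma 4.1 and divide the result by $H^3$.

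The error is at most $\eta_i/H^3\le g/H^2\le g/\log^2N$. An arc with positive excess for the slope $\beta_{i+J}$ has charge at least $\tau_i$. By Markov's inequality, this happens with probability at most $C_{i+J}H^4(x_e+N^{-2})$. Both $\beta_{i+J}$ and $C_{i+J}H^4$ are $2^{O(\sqrt{\log N})}$. □

# 5 Rounding with polylogarithmic loss (Theorem 2.3, regime (b))

In Section 4, both recursive calls pay for the full violation probability of an arc. We now split the probability space instead, so that each violation is paid for only once.

In this section, let $\beta_k:=2(1+\gamma)^k$ and $C_k:=2(k+1)(1+\gamma)^{8k}$.

**Lemma 5.1.** *Let $i,j\ge0$ and $k=i+j$. Let $Z$ be a local distribution on $U$ of degree at least $3k+2$ with labels in $[0,\rho_i]$, and let $\varphi(v)=\mathbb EZ_v$. One can sample $Y$ with $|Y-\varphi|\le\eta_i$ such that every arc $e$ within $U$ satisfies*
$$\mathbb E\,\mathrm{ch}_{\beta_k,\tau_i}(Y,e)\le C_k\,\rho_i\big(x_e(Z)+2^kH^{-j}\big).$$
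*The procedure is a recursion of depth at most $k$ in which each call makes at most $2|U|^3$ further calls.*

*Proof.* Drop the indices of $\rho_i,\eta_i,w_i,\tau_i$, and write $x_e=x_e(Z)$. Every arc $e=(u,v)$ satisfies
$$\mathbb E(Z_v-Z_u)_+\le\ell_e+\rho x_e.\tag{10}$$
We use induction on $k$. If $i=0$, apply Lemma 3.1 and (10). If $j=0$, return $\varphi$, whose charges are at most $2\rho$. Now let $i,j\ge1$, and define
$$D(u,v):=\mathbb E|Z_u-Z_v|,\qquad T:=\frac\rho{2H},\qquad U_c:=\Big\{v\in U:D(c,v)\le\frac T{2H}\Big\}.$$
Note that $D$ satisfies the triangle inequality and that $T/(2H)=H\eta/4$.

*A min-max formula.* For $c\in U$ and $a,b\in U_c$, consider the events
$$\mathcal E_a^+:=\{Z_a-Z_c>T\},\qquad\mathcal E_b^-:=\{Z_b-Z_c<-T\}.$$
For $v\in U_c$, define two random variables:

- $Q_v^+$ equals $(Z_v-Z_c)_+$ if $\mathcal E_a^+$ occurs, and $\min\{(Z_v-Z_c)_+,T\}$ otherwise.
- $Q_v^-$ equals $(Z_v-Z_c)_-$ if $\mathcal E_b^-$ occurs, and $\min\{(Z_v-Z_c)_-,T\}$ otherwise.

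Set
$$Q_v:=Q_v^+-\frac{1-\gamma}{1+\gamma}\,Q_v^-,\qquad h_{cab}(v):=\varphi(c)+(1+\gamma)\,\mathbb EQ_v.$$
We have $Q_v^+\le(Z_v-Z_c)_+$, with equality if $a=v$. Likewise $Q_v^-\le(Z_v-Z_c)_-$, with equality if $b=v$. Using $(1+\gamma)z_+-(1-\gamma)z_-=z+\gamma|z|$, we obtain for $v\in U_c$ that
$$f_{cb}(v):=\max_{a\in U_c}h_{cab}(v)=h_{cvb}(v)\ge h_{cvv}(v)=\varphi(v)+\gamma D(c,v).\tag{11}$$
Since $f_{vv}(v)=\varphi(v)$, it follows that $\varphi=\min_{c,b}f_{cb}$.

*Rounding $h_{cab}$.* Let $\mathcal E=\mathcal E_a^+\cup\mathcal E_b^-$ and $p=\Pr[\mathcal E]$. By Markov's inequality, $p\le1/H$. Define two local distributions on $U_c$:

- $Z'_v:=Q_v+T$, conditioned on the complement of $\mathcal E$. Its labels lie in $[0,2T]=[0,\rho_{i-1}]$.
- $Z''_v:=Q_v+Z_c$, conditioned on $\mathcal E$. This value lies between $Z_c$ and $Z_v$, hence in $[0,\rho]$.

Apart from $Z_v$, these definitions involve only $Z_a,Z_b,Z_c$. So both local distributions have degree at least $3(k-1)+2$. For fixed $Z_a,Z_b,Z_c$, the map $Z_v\mapsto Q_v$ is nondecreasing, 1-Lipschitz, and the same for all $v$. Thus $(\ast)$ gives the key inequality
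$$(1-p)\,x_e(Z')+p\,x_e(Z'')\le x_e.\tag{12}$$
Moreover, $h_{cab}(v)=(1+\gamma)\big((1-p)\mathbb EZ'_v+p\,\mathbb EZ''_v\big)+z$ for a constant $z$ that does not depend on $v$.

Round $Z'$ recursively with parameters $(i-1,j)$, and $Z''$ with parameters $(i,j-1)$. Mix the results by Lemma 3.2 to obtain $M$. (If $p=0$, omit $Z''$ and let $M$ be the rounding of $Z'$.) Set $Y_{cab}:=(1+\gamma)M+z$. Then
$$|Y_{cab}-h_{cab}|\le(1+\gamma)(\eta_{i-1}+p\eta+w)\le6w.$$
By the induction hypothesis, Lemma 3.2, and (1), every arc $e$ within $U_c$ satisfies
$$\begin{aligned}\mathbb E\,\mathrm{ch}_{\beta_k,\tau}(Y_{cab},e)&\le(1+\gamma)\,C_{k-1}\rho\Big(x_e(Z')+2^{k-1}H^{-j}+(1+\gamma)p\big(x_e(Z'')+2^{k-1}H^{1-j}\big)\Big)\\&\le(1+\gamma)^2\,C_{k-1}\rho\,\big(x_e+2^kH^{-j}\big).\end{aligned}$$
The second line uses (12), $pH\le1$, and $(1+\gamma)(1-p)\ge1$, which holds because $p\le\gamma/2$.

*Gluing over $a$.* For each pair $(c,b)$, apply the maximum version of Lemma 3.3 to the functions $h_{cab}$, with $\delta=6w$ and independent shifts. This combines the $Y_{cab}$ into a function $Y_{cb}$ with $|Y_{cb}-f_{cb}|\le6(2K+1)w$. All functions involved have domain $U_c$. So (3) and property 1 give, for every arc $e$ within $U_c$,
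$$\mathbb E\,\mathrm{ch}_{\beta_k,\tau}(Y_{cb},e)\le(1+\gamma)^5\,C_{k-1}\rho\,\big(x_e+2^kH^{-j}\big).$$

*Gluing over $(c,b)$.* Apply Lemma 3.3 to the functions $f_{cb}$, with $\delta=6(2K+1)w$ and again independent shifts. This combines the $Y_{cb}$ into the output $Y$. As $(2K+2)\delta\le24(K+1)^2w\le\eta$, we have $|Y-\varphi|\le\eta$, and (9) holds.

Let $e=(u,v)$, and let $(c,b)$ attain the minimum at $u$. If $v\in U_c$, the charge of $Y$ is at most that of $Y_{cb}$, by (3). Otherwise $D(c,v)>H\eta/4$, whereas (11) and property 2 give $D(c,u)\le\eta/\gamma\le H\eta/8$. Hence $D(u,v)\ge H\eta/8\ge\eta+\tau$. By (9), the identity $z=2z_+-|z|$, and (10),
$$Y(v)-Y(u)\le2\,\mathbb E(Z_v-Z_u)_+-D(u,v)+\eta\le2\ell_e+2\rho x_e-\tau.$$
In this case, the charge is at most $2\rho x_e$ by (2). Using property 1 once more, we conclude that
$$\mathbb E\,\mathrm{ch}_{\beta_k,\tau}(Y,e)\le\big(2+(1+\gamma)^8C_{k-1}\big)\,\rho\,\big(x_e+2^kH^{-j}\big).$$
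The first factor is at most $C_k$. □

*Proof of Theorem 2.3 in regime (b).* Let $j=\lceil\log N\rceil$, $\gamma=1/j$, and $H=24(K+1)^2=O(\log^4N)$. Let $i=\lceil\log_Hg\rceil\le j$ and $k=i+j$. Then $3k+2\le d$, $\beta_k=O(1)$, $C_k=O(\log N)$, and $2^kH^{-j}\le4^{-j}\le N^{-2}$.

As before, multiply labels and lengths by $H^3$, apply Lemma 5.1, and divide by $H^3$. The error is at most $g/H^2$. An arc has positive excess with probability at most $C_kH^4\gamma^{-1}(x_e+N^{-2})$, and this factor is polylogarithmic. There are $N^{O(\log N)}$ calls. Each works with a local distribution derived from $Z$, whose description has size $N^{O(\log N)}$. □

# 6 From rounded labels to strategies

## 6.1 Exact delays (proof of Theorem 2.2)

Start with $F=\emptyset$, and repeat the following round while the distance $L_0$ from $S$ to $S'$ in $(U,A\setminus F)$ is less than $L$. Let $g=L-L_0$. Let $\pi(v)$ be the minimum of $L_0$ and the distance from $S$ to $v$ in this graph. Define
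$$\ell'_e:=\ell_e+\pi(u)-\pi(v)\ge0\quad\text{for }e=(u,v)\in A\setminus F,\qquad Z_v:=\min\{g,(X_v-\pi(v))_+\}.$$
The labels $X-\pi$ violate an arc for $\ell'$ exactly when $X$ violates it for $\ell$. By $(\ast)$, the violation probabilities of $Z$ for $\ell'$ are therefore at most $x_e(X)$. Moreover, $\pi=0$ on $S$ and $\pi=L_0$ on $S'$. Hence $\mathbb EZ_v\le pg$ on $S$ and $\mathbb EZ_v\ge(p+\zeta)g$ on $S'$.

Apply Theorem 2.3 to $Z$ and $(U,A\setminus F)$ with lengths $\ell'$. Let $F'$ consist of the arcs with $Y(v)-Y(u)>\Lambda\ell'_e$. We *accept* $F'$ if $|F'|\le8\Lambda k$ and all its arcs have $x_e(X)>0$.

The second condition fails with probability at most $\Lambda/N\le1/4$. If $k=0$, it implies the first one. If $k\ge1$, then $\mathbb E|F'|\le2\Lambda k$, so the first condition fails with probability at most $1/4$. We resample until we accept, which takes at most two trials in expectation, and add $F'$ to $F$.

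The error of $Y$ is at most $\zeta g/4$. So $Y$ increases by at least $\zeta g/2$ along every remaining $S$–$S'$ path $Q$, which gives
$$\ell(Q)=L_0+\ell'(Q)\ge L_0+\frac{\zeta g}{2\Lambda}.$$
Each round thus multiplies the integer $g$ by at most $1-\zeta/(2\Lambda)$. There are $O(\Lambda\zeta^{-1}\log N)=O(\Lambda\log^3N)$ rounds, and each adds at most $8\Lambda k$ arcs. □

## 6.2 The relaxation and its rounding (proof of Theorem 2.1)

*The relaxation.* Build a graph $\hat G$ with a vertex $r^+$ and two vertices $v^-,v^+$ for every $v\ne r$. It has an arc $(v^-,v^+)$ of length 0 for every $v\ne r$, and an arc $(u^+,v^-)$ of length 1 for every $(u,v)\in E$ with $v\ne r$. We solve the following LP over local distributions $X$ of degree $d$ on $\hat G$ with labels in $\{0,\dots,n+1\}$:
$$\begin{aligned}\min\quad&\textstyle\sum_{v\in V}\omega_v\Pr[X_{v^+}\le n]\\&\Pr[X_{r^+}=0]=1\\&\Pr[X_{v^+}=n+1]=1&&\forall v\in\Gamma\\&\Pr[X_{v^-}>X_{u^+}+1]=0&&\forall(u,v)\in E,\ v\ne r\\&\textstyle\sum_{v\ne r}\Pr[X_{v^-}\le t\text{ and }X_{v^+}>X_{v^-}]\le b_t&&\forall t\in[n].\end{aligned}$$

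A feasible strategy gives a deterministic solution whose value is its burned weight. Let $X_{v^+}$ be the step in which $v$ catches fire, or $n+1$ if it never does. Let $X_{v^-}$ be the first step in $[n]$ that begins with a burning in-neighbor of $v$, or $n+1$ if there is none. If $X_{v^-}\le t$ and $X_{v^+}>X_{v^-}$, then $v\in R_{\le t}$, so the last constraints hold. The others are immediate. In particular, an infeasible LP certifies that no strategy is feasible. From now on, let $X$ be an optimal LP solution.

*Phases.* Group the steps by which of the sets $\{0\},\{1\},\{2,3\},\{4,\dots,7\},\dots$ contains $b_t$. This gives $q\le\log n+2$ phases. Phase $h$ consists of the steps $t_{h-1}+1,\dots,t_h$, where $0=t_0<\dots<t_q=n$.

Let $\zeta:=\varepsilon/((1+\varepsilon)q)$, which is at least $4/\log^2N$ for large $N$. For $h=0,\dots,q$, define
$$S_h:=\{v\in V:\Pr[X_{v^+}>t_h]\le h\zeta\}.$$
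We will ensure that only vertices of $S_h$ burn by the end of step $t_h$.

For phase $h$, let $L=t_h-t_{h-1}+1$ and $X':=\min\{L,(X-t_{h-1})_+\}$. By $(\ast)$, $X'$ never violates an arc of length 1. It violates $(v^-,v^+)$ only if $X_{v^-}\le t_h$ and $X_{v^+}>X_{v^-}$. Hence $\sum_ex_e(X')\le b_{t_h}$. Moreover,
$$\Pr[X'_{v^+}>0]\le(h-1)\zeta\quad\forall v\in S_{h-1},\qquad\Pr[X'_{v^+}=L]>h\zeta\quad\forall v\notin S_h.$$
Apply Theorem 2.2 with $S=\{v^+:v\in S_{h-1}\}$ and $S'=\{v^+:v\notin S_h\}$. It returns only arcs of the form $(v^-,v^+)$. Let $F_h\subseteq V$ be the set of the corresponding vertices, so that $|F_h|\le O(\Lambda^2\log^3N)\cdot b_{t_h}$.

*The strategy.* In the first step of phase $h$, fireproof all vertices of $F_h$ that are neither burning nor already fireproofed. For every step $t$ of phase $h$, the definition of the phases gives $\sum_{h'\le h}b_{t_{h'}}\le4b_t$. This proves the bound on $|R_{\le t}|$.

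We show by induction that only vertices of $S_h$ burn by the end of step $t_h$. For $h=0$, this says that $r\in S_0$. Let $h\geq 1$, and let $v$ be burning after step $t_h$. Tracing the fire backward gives a path to $v$ with at most $t_h-t_{h-1}$ arcs. Its first vertex was burning after step $t_{h-1}$, and so lies in $S_{h-1}$. Its other vertices caught fire during phase $h$, and so do not lie in $F_h$. This yields a path in $\hat G$ from $S$ to $v^+$ that has length less than $L$ and avoids the deleted arcs. Therefore $v\in S_h$.

Finally, every $v\in S_q$ satisfies $\Pr[X_{v^+}\le n]\ge1-q\zeta=1/(1+\varepsilon)$. Thus $S_q\cap\Gamma=\emptyset$, and the weight of $S_q$ is at most $1+\varepsilon$ times the LP value. □

# 7 Hardness (Theorem 1.4)

We use the following result on graphs with unit lengths and unit vertex costs.

**Theorem 7.1** (Lee [10, Theorem 1.3, item 3]). *Assume the UGC. For every constant $c$, there is a constant $L$ for which the following task is NP-hard. The input is an undirected graph $G$ with vertices $s,t$ such that deleting some unknown set $C^*\subseteq V\setminus\{s,t\}$ makes their distance at least $L$. The task is to find $C\subseteq V\setminus\{s,t\}$ with $|C|\le c|C^*|$ whose deletion makes their distance at least $L/c$.*

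*Proof of Theorem 1.4.* Suppose that RMFC on undirected graphs has an $\alpha$-approximation for an integer $\alpha\ge1$. We solve the above task for $c=4\alpha$. We may assume that $L\ge2$, so $s$ and $t$ are not adjacent. The case $C^*=\emptyset$ is trivial. By trying all values and keeping the smallest valid output, we may also assume that we know $k=|C^*|\ge1$. Let $m=kL$ and $M=4\alpha k$.

A *connection of length $\lambda$* consists of $2\alpha m+1$ internally disjoint new paths with $\lambda$ edges each. Take a root $r$, a set $\Gamma$ of $ML=4\alpha m$ new vertices, and $L$ disjoint copies of $G-\{s,t\}$. In every copy:

- replace each edge by a connection of length $M$;
- join each neighbor of $s$ to $r$ by a connection of length $m+M$;
- join each neighbor of $t$ to each vertex of $\Gamma$ by a connection of length $M$.

Budget 1 suffices for this instance. In the first $m$ steps, fireproof all copies of $C^*$, none of which is burning yet. Every remaining path from $r$ to $\Gamma$ has length at least $m+ML$. So we can fireproof all of $\Gamma$ in the next $ML$ steps.

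The algorithm therefore returns a strategy with budget at most $\alpha$. Let $R$ be the set it fireproofs in the first $2m$ steps, so $|R|\le2\alpha m$. Then $R$ misses some vertex $z\in\Gamma$, and it misses the interior of some path in every connection. Moreover, some copy of $G-\{s,t\}$ has at most $2\alpha m/L=2\alpha k$ of its original vertices in $R$. Let $C$ be the corresponding vertex set of $G$.

Suppose that $G-C$ has an $s$–$t$ path with at most $L/(4\alpha)$ edges. Then there is an $r$–$z$ path that avoids $R$ and has length at most $m+ML/(4\alpha)=2m$. So $z$ burns, a contradiction. Hence $C$ solves the task. □

# 8 Additional proofs

*Proof of Theorems 1.1 and 1.2.* Write $B_{\le t}=B_1+\dots+B_t$. The optimal stretch $\alpha^*$, if finite, is either 0 or of the form $a/B_{\le t}$ with $a,t\in[n]$. For each such candidate $\alpha$, in increasing order, apply Theorem 2.1 with $\varepsilon=1$, $\omega=0$, and $b_t=\min\{n,\lfloor\alpha B_{\le t}\rfloor\}$. We obtain a strategy for some $\alpha\le\alpha^*$, and its stretch is at most $O(\Lambda^2\log^3N)\cdot\alpha^*$. Regimes (a) and (b) give the two results for SRMFC.

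For RMFC, set $B_t=1$ for all $t$. The optimal stretch is then at most the optimal budget. Given a strategy of stretch $\alpha$, fireproof the same vertices in the same order, $\lceil\alpha\rceil$ per step, as in [4]. No vertex is fireproofed later than before. By induction on the steps, the set of burning vertices is always contained in the original one. The new strategy is therefore valid and protects $\Gamma$. □

*Proof of Theorem 1.3.* Apply Theorem 2.1 with $\Gamma=\emptyset$ and $b_t=\min\{n,\lfloor B_{\le t}\rfloor\}$. □
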